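# Concentration of Measure on Real Algebraic Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** A theorem of Gromov (Birkhäuser 1999) says that complex projective manifolds of fixed degree and codimension, with their intrinsic metrics, concentrate to a point as the dimension grows. Over the reals this fails already for smooth connected quadrics, and the classical finiteness theorems for real varieties have constants that depend on the dimension.

We prove a dimension-free real counterpart. Every $m$-dimensional real algebraic manifold in a round sphere has a countable partition into pieces that satisfy a Gaussian isoperimetric inequality. The volumes of the pieces obey an entropy bound involving only the degree and the codimension. Consequently, apart from a set of small volume, the manifold consists of boundedly many pieces, each concentrated at the optimal scale $m^{-1/2}$. No curvature bound is assumed, and singularities and boundaries are allowed.

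As applications, we show that the limits of such manifolds of non-vanishing volume are purely atomic, and we bound the number of low-energy modes outside a small set independently of the dimension.

## 1 Introduction

### 1.1 Background

**Lévy families.** A sequence of metric probability spaces is a *Lévy family* if its $1$-Lipschitz functions are, uniformly, closer and closer to constants in probability. The unit spheres $S^m$ are the first example: such a function fluctuates by $O(m^{-1/2})$. Most Riemannian examples come from a lower Ricci curvature bound [GM83] or from symmetry. For the classical groups, even the limit at the critical scale has recently been identified [CSUY26].

**Algebraic varieties.** Gromov found a source of concentration that needs neither curvature nor symmetry. Complex algebraic submanifolds of $\mathbb{CP}^N$ of fixed degree and codimension form a Lévy family as $N\to\infty$, for the length distance of the induced metric [Gro99, Chapter $3\frac12$].

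A real variety can be disconnected, or connected only through narrow passages, so one must allow it to break into pieces. In a fixed dimension the degree controls this in several ways. It bounds the number of components [Mil64], the number of pieces on which the inner and outer distances are comparable [Kur92], and the number of small Laplace eigenvalues [Gro92]. These bounds all depend on the dimension, and necessarily so: a quartic in $S^N$ can have $2^{N+1}$ components. We are led to the following question.

> **(Q)** Does the bulk of a real algebraic manifold of bounded degree consist of boundedly many concentrated pieces, with bounds independent of the dimension?

We know of no source that states (Q) as a conjecture, and of no earlier answer to it.

### 1.2 Overview of the results

Theorem 1.1 and Corollary 1.2 answer (Q) affirmatively, with volume measured relative to that of a great sphere. Each piece satisfies the same isoperimetric, log-Sobolev and concentration inequalities as the sphere, up to an explicit factor. Theorem 1.3 describes the limit spaces. Proposition 1.5 shows that one can neither reduce to a single piece nor discard the exceptional set.

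### 1.3 Main results

**Real algebraic manifolds.** Let $Z\subset\mathbb{CP}^N$ be a reduced algebraic set defined over $\mathbb R$, of pure dimension $m\ge2$, codimension $k=N-m$ and degree at most $d$. Let $q$ be a real form of degree at most $b$ that vanishes identically on no irreducible component of $Z$. Then
$$X(Z,q):=\{x\in S^N:\ [x]\text{ is a smooth point of }Z,\ q(x)\ne0\}$$
is a smooth $m$-manifold. A *real algebraic manifold of type $(k,d,b)$* is a non-empty union $X$ of connected components of $X(Z,q)$. Zero sets and positivity sets of polynomials are of this form up to null sets (Section 6.1).

We give $X$ the induced Riemannian metric. The word *Lipschitz* refers to its length distance, which is $+\infty$ between different components. Put
$$\sigma:=\frac{\mathcal H^m}{\mathcal H^m(S^m)},\qquad D:=d(d+b),\qquad \ell(a):=\sqrt{\log(ed/a)}\quad(0<a\le d).$$
We always have $\sigma(X)\le d$. If $\sigma(\Omega)>0$, we write $\mu_\Omega$ for the normalised restriction of $\sigma$ to $\Omega$.

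**Decomposition.** Let $\gamma$ be the standard Gaussian measure on $\mathbb R$, with density $\varphi$. Its isoperimetric profile $I$ is defined by $I(\gamma(-\infty,y])=\varphi(y)$ and $I(0)=I(1)=0$. A probability measure $\mu\ll\sigma$ on $X$ satisfies the *Gaussian isoperimetric inequality* $\mathsf{GI}(L)$ if
$$\int_{\mathbb R}I\big(\mu(f>t)\big)\,dt\le L\int_X|\nabla f|\,d\mu\qquad\text{for every Lipschitz }f:X\to\mathbb R .$$

**Theorem 1.1** (Section 4). *Let $X$ be a real algebraic manifold of dimension $m$ and type $(k,d,b)$. Up to a null set, $X$ is the disjoint union of finitely or countably many Borel sets $\Omega_j$, of volumes $\omega_j=\sigma(\Omega_j)>0$, such that the following hold.*

- *(Entropy bound)* $\displaystyle\sum_j\omega_j\,\ell(\omega_j)\le 8(k+1)D$.
- *(Isoperimetry) Each $\mu_{\Omega_j}$ satisfies $\mathsf{GI}(L_j)$ with $\displaystyle L_j=\frac{80(k+1)\,\ell(\omega_j)}{\sqrt m}$.*

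**Corollary 1.2** (Section 4). *Let $\varepsilon>0$, and put $M=8(k+1)D/\varepsilon$ and $L=80(k+1)M/\sqrt m$. There is a set $E\subset X$ with $\sigma(E)\le\varepsilon$ whose complement is a disjoint union of $J\le e^{M^2}$ pieces $\Omega$ with the following property. For every $1$-Lipschitz $f:X\to\mathbb R$ and every $t>0$,*
$$\mu_\Omega\big(|f-\operatorname{med}_{\mu_\Omega}f|>t\big)\le e^{-t^2/2L^2},\qquad \operatorname{Ent}_{\mu_\Omega}(f^2)\le2L^2\int|\nabla f|^2\,d\mu_\Omega .$$

For example, consider the zero set in $S^{m+1}$ of a form of degree $d$. After removing volume $\varepsilon$, it has at most $\exp(256d^4/\varepsilon^2)$ pieces, each concentrated at the scale $2560\,d^2/(\varepsilon\sqrt m)$.

**Limit spaces.** Limits of spaces of unbounded dimension are described by Gromov's pyramids, which can be represented by extended metric measure spaces (emm-spaces). We recall these notions in Section 2.3. Let $tX$ denote $X$ with its distance multiplied by $t$ and with the measure $\mu_X$, and let $\mathcal P(tX)$ be its pyramid. A probability measure is *$L$-normal* if the law of every $1$-Lipschitz function is the image of $\gamma$ under a non-decreasing $L$-Lipschitz map.

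**Theorem 1.3** (Section 5). *Let $X_n$ be real algebraic manifolds of type $(k,d,b)$ and dimension $m_n$. Suppose that*
$$\sigma(X_n)\to v>0,\qquad t_n/\sqrt{m_n}\to\lambda\in[0,\infty),\qquad \mathcal P(t_nX_n)\to\mathcal P .$$
*Then $\mathcal P$ is the pyramid of an emm-space whose measure is a finite or countable mixture $\sum_jw_j\mu_j$, where*

- $\sum_jw_j\,\ell(vw_j)\le8(k+1)D/v$;
- *$\mu_j$ is $80(k+1)\lambda\,\ell(vw_j)$-normal.*

*If $\lambda=0$, every $\mu_j$ is a Dirac mass.*

The space of pyramids is compact, so the last hypothesis always holds along a subsequence. Taking $t_n=1$ and $m_n\to\infty$ gives the real form of Gromov's theorem: the limit need not be a point, but it is purely atomic.

### 1.4 Some applications

**Low-energy modes.** The next statement bounds the number of small eigenvalues independently of the dimension, provided that we ignore the modes carried by one fixed small set.

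**Corollary 1.4** (Section 6.2). *Let $E,J,L$ be as in Corollary 1.2. Every finite family of Lipschitz functions $f_i$ that is orthonormal in $L^2(X,\sigma)$ satisfies*
$$\sum_i\int_{X\setminus E}f_i^2\,d\sigma\le J+L^2\sum_i\int_X|\nabla f_i|^2\,d\sigma .$$

**Optimality.**

**Proposition 1.5** (Section 6.3). *The following hold.*

1. *There are smooth connected quadrics $X_N\subset S^N$ with $\sigma(X_N)\to2$ that do not form a Lévy family.*
2. *For fixed small $\varepsilon$, the number $J$ must in general grow at least exponentially with the degree.*
3. *There are quartic hypersurfaces in $S^N$ in which every piece has relative volume at most $2^{-N-1}$.*
4. *The order $m^{-1/2}$ cannot be improved.*

### 1.5 Further remarks

**The role of the volume.** The error $\varepsilon$ is absolute. For a fixed type, Corollary 1.2 covers almost all of $X$ by Lévy families as soon as $\sigma(X)\sqrt m\to\infty$. It gives no such information for smaller volumes. We also do not know whether $J$ can be polynomial in $1/\varepsilon$, or how it should depend on the degree.

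**The role of the codimension.** If $Z$ is irreducible, its linear span has dimension at most $m+d-1$ [Har92, Lecture 18]. Passing to this span, we may assume $k\le d-1$. The bounds then depend on the degrees alone.

**Related work and techniques.** Submanifolds satisfy a dimension-free log-Sobolev inequality with a term involving the squared mean curvature [Bre22]. That term is not controlled by the degree, so we use integral geometry instead. Three known ideas enter the proof.

- Rotating a Gaussian vector and counting sign changes is Kane's method for polynomial threshold functions [Kan11]. For $k=0$, our Theorem 3.3 is essentially his surface area bound combined with isoperimetry.
- The passage from hypercontractivity to the isoperimetry of small sets is due to Ledoux [Led94].
- Cutting repeatedly along cheap cuts is standard in graph clustering [KVV04].

We combine these on a lower-dimensional variety by working with the number of its points in a moving linear section.

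## 2 Preliminaries

### 2.1 Integral geometry

Let $A$ be a Borel subset of a smooth $j$-dimensional submanifold of $S^N$. Let $V\subset\mathbb R^{N+1}$ be a uniformly random linear subspace of dimension $N+1-j$. The Crofton formula [How93] states that
$$\mathbb E\,\#(A\cap V)=2\,\mathcal H^j(A)/\mathcal H^j(S^j).\tag{2.1}$$
For $j=m$, Bézout's theorem gives $\#(X\cap V)\le2d$ almost surely, so $\sigma(X)\le d$.

We measure hypersurfaces of $X$ by $\tau:=\mathcal H^{m-1}/\mathcal H^{m-1}(S^{m-1})$. Since
$$\frac{\mathcal H^m(S^m)}{\mathcal H^{m-1}(S^{m-1})}=\int_{-\pi/2}^{\pi/2}\cos^{m-1}\theta\,d\theta\le\sqrt{\frac{2\pi}{m-1}}\le\frac4{\sqrt m},$$
the coarea formula gives, for smooth $f$ and Borel $A\subset X$,
$$\int_{\mathbb R}\tau(A\cap\{f=t\})\,dt\le\frac4{\sqrt m}\int_A|\nabla f|\,d\sigma.\tag{2.2}$$

### 2.2 Gaussian inequalities

**Hypercontractivity.** Let $G,G'$ be independent standard Gaussian vectors, and put $G^\delta=\cos\delta\,G+\sin\delta\,G'$. Nelson's theorem [Nel73], applied to the indicator of a Borel set $S$, gives for $0\le\delta\le\pi/2$
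$$\mathbb P(G\in S,\ G^\delta\in S)\le\mathbb P(G\in S)^{2/(1+\cos\delta)}\le\mathbb P(G\in S)^{1+\delta^2/4}.\tag{2.3}$$
We also use the bound
$$I(s)\le s\sqrt{2\log(1/s)}.\tag{2.4}$$
Indeed, $I(s)/s$ is the mean of $\gamma$ conditioned on a right half-line of measure $s$. By Jensen's inequality, $e^{rI(s)/s}\le e^{r^2/2}/s$ for all $r>0$, and we optimise over $r$.

**Rearrangement.** The following consequence of isoperimetry is classical.

**Lemma 2.1.** *If $\mu$ satisfies $\mathsf{GI}(L)$, then $\mu$ is $L$-normal. Moreover, every Lipschitz $f$ satisfies*
$$\operatorname{Ent}_\mu(f^2)\le2L^2\int|\nabla f|^2d\mu,\qquad \operatorname{Var}_\mu f\le L^2\int|\nabla f|^2d\mu .$$

*Proof.* Let $T$ be non-decreasing with $T_\#\gamma=f_\#\mu$. Let $g$ be a Borel function with $0\le g\le\operatorname{Lip}f$ and $g(f)=\mathbb E_\mu[\,|\nabla f|\mid f\,]$.

Fix $y_1<y_2$, and apply $\mathsf{GI}(L)$ to the truncation of $f$ at the levels $T(y_1)$ and $T(y_2)$. For $t$ strictly between these levels, $I(\mu(f>t))\ge\min_{[y_1,y_2]}\varphi$. Therefore
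$$\big(T(y_2)-T(y_1)\big)\min_{[y_1,y_2]}\varphi\le L\int_{\{T(y_1)<f<T(y_2)\}}|\nabla f|\,d\mu\le L\max_{[y_1,y_2]}\varphi\int_{y_1}^{y_2}g(T(y))\,dy .$$
Subdividing the interval shows that $T$ is Lipschitz, with $T'\le L\,g\circ T$ almost everywhere. This proves normality.

By Jensen's inequality, $\int T'^2d\gamma\le L^2\int|\nabla f|^2d\mu$. The Gaussian log-Sobolev and Poincaré inequalities, applied to $T$, give the remaining claims. ∎

### 2.3 Pyramids and extended metric measure spaces

An *mm-space* is a complete separable metric space with a Borel probability measure, which we take to have full support. An *emm-space* [AGS14] is a Polish space with a Borel probability measure and a complete, lower semicontinuous distance with values in $[0,\infty]$ that induces a finer topology. After completing its finitely many components, $tX$ is an emm-space.

A space *dominates* another if it maps to it by a measure-preserving map that is $1$-Lipschitz on a set of full measure. A *pyramid* is a non-empty family of mm-spaces that is directed and downward closed for domination, and closed for Gromov's box distance [Gro99, Shi16]. The pyramid $\mathcal P(\mathsf Y)$ of an emm-space is the box-closure of the family of mm-spaces that it dominates [GSV26].

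We need two facts about convergence.

- If $\mathcal P_n\to\mathcal P$, then every member of $\mathcal P$ is a box-limit of members of $\mathcal P_n$. This is part of the definition.
- A box-convergent sequence and its limit embed isometrically in one complete separable metric space so that the measures converge weakly [Löh13].

**Theorem 2.2** ([GSV26, Section 3]). *For every pyramid $\mathcal P$ there are $Y_s\in\mathcal P$, $s\in\mathbb N$, and $1$-Lipschitz measure-preserving maps $Y_{s+1}\to Y_s$ with the following properties.*

- *The inverse limit $\mathsf Y$, with the product topology, the supremum distance and the Kolmogorov measure, satisfies $\mathcal P(\mathsf Y)=\mathcal P$.*
- *Every measurable function on $\mathsf Y$ that is $1$-Lipschitz on a set of full measure is a limit in measure of pull-backs of $1$-Lipschitz functions on the spaces $Y_s$.*

## 3 An isoperimetric inequality for partitions

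Throughout Sections 3 and 4, $X$ has dimension $m$ and type $(k,d,b)$.

A *smooth partition* of $X$ is a finite family of disjoint non-empty open sets $A_i\subset X$ such that $\Gamma:=X\setminus\bigcup_iA_i$ is a finite union of smooth hypersurfaces with $\tau(\Gamma)<\infty$. We call $\Gamma$ the *interface*. It may be empty, and it does not include the boundary or the singularities of $\overline X$.

### 3.1 Linear projections

Let $B\subset\mathbb R^{N+1}$ be a $k$-dimensional subspace such that $\mathbb P(B_{\mathbb C})\cap Z=\emptyset$. Projection from $\mathbb P(B_{\mathbb C})$ defines a finite map $\pi_B:Z\to\mathbb{CP}^m$.

**Lemma 3.1.** *There is a form $h$ of degree at most $d-1$, vanishing identically on no component of $Z$, such that $Z$ is smooth and $\pi_B$ is a local biholomorphism at every point of $Z\setminus\{h=0\}$.*

*Proof.* If $k=0$, take $h=1$. Otherwise write $\pi_B=[y_0:\dots:y_m]$ and $d_0=\deg Z$. A general fibre of $\pi_B$ has $d_0$ points. Choose a linear form $w$ such that
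$$\psi=[y_0:\dots:y_m:w]:Z\to\mathbb{CP}^{m+1}$$
is injective on one such fibre.

The map $\psi$ is finite. Its image is a hypersurface of degree at most $d_0$ that avoids $[0:\dots:0:1]$, so it is defined by a square-free form $F(y,w)$ that is monic in $w$. The chosen fibre shows that $\deg F=d_0$. Hence $\psi$ is birational onto its image.

Put $h=\partial_wF(y,w)$. It vanishes identically on no component, because $F$ is square-free and monic. Where $h\ne0$, the hypersurface $\{F=0\}$ is smooth and projects locally biholomorphically to $\mathbb{CP}^m$. Finally, a finite birational map is an isomorphism over the smooth locus of its target. ∎

### 3.2 Counting points along a pencil

Let $G=(g_0,\dots,g_k)$ and $G'$ be independent standard Gaussian $(N+1)\times(k+1)$ matrices. For a smooth partition, put
$$u_i(G):=\#(A_i\cap\operatorname{span}G).$$
By (2.1), $\mathbb E\,u_i(G)=2\sigma(A_i)$. The next lemma says that these counts are, in total, insensitive to small rotations of $G$.

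**Lemma 3.2.** *For any numbers $\delta_i>0$,*
$$\sum_i\frac1{\delta_i}\,\mathbb E\big|u_i(G)-u_i(G^{\delta_i})\big|\le\frac4\pi(k+1)\big(\tau(\Gamma)+D\big).$$

*Proof.* We first rotate a single column. Let $g'$ be the first column of $G'$, and set
$$B=\operatorname{span}(g_1,\dots,g_k),\qquad \Lambda=\operatorname{span}(g_0,g',B),\qquad z(\theta)=\cos\theta\,g_0+\sin\theta\,g',$$
$$U_i(\theta)=u_i(z(\theta),g_1,\dots,g_k).$$
By (2.1), $\mathbb E\,\#(\Gamma\cap\Lambda)=2\tau(\Gamma)$. In particular $\Gamma\cap\Lambda$ is almost surely finite.

*The section by $\Lambda$ has few arcs.* Almost surely $\mathbb P(B_{\mathbb C})$ misses $Z$, since $(k-1)+m<N$. Take $h$ from Lemma 3.1 and put $R=Z\cap\{hq=0\}$. The set $\pi_B(R)$ is a proper algebraic subset of $\mathbb{CP}^m$. Given $B$, the subspace $\Lambda$ projects to a uniformly random real line in $\mathbb{CP}^m$, and almost surely this line is not contained in $\pi_B(R)$.

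Let $C=Z\cap\mathbb P(\Lambda_{\mathbb C})$, with its reduced structure. It is a curve of degree at most $d$, defined over $\mathbb R$. Each of its components maps onto the line, so none lies in $R$. Hence $hq$ vanishes at no more than $d(d-1+b)\le D$ points of the normalisation $\widetilde C$.

Outside $R$, the curve $C$ is smooth by Lemma 3.1 and agrees with $\widetilde C$. The real points of $\widetilde C$ form finitely many circles. Therefore $C(\mathbb R)\setminus R$ consists of finitely many circles and at most $D$ open arcs.

The preimage of this set in $S^N$ is a double cover. It consists of circles and at most $2D$ arcs, and each of these lies in $X$ or is disjoint from it. Keep those in $X$ and remove the points of $\Gamma$. Removing a point adds at most one arc. We obtain a one-dimensional manifold $W\subset X\cap\Lambda$ such that:

- $(X\cap\Lambda)\setminus W$ is finite;
- $W$ consists of finitely many circles and at most $2D+\#(\Gamma\cap\Lambda)$ arcs;
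- each component of $W$ lies in a single $A_i$.

*The counts have small total variation.* Let $P$ be the orthogonal projection onto $B^\perp$, and let $c$ be the unit circle of the plane $P\Lambda$. By Lemma 3.1, the map $x\mapsto Px/|Px|$ is a local diffeomorphism $W\to c$ with finite fibres. Let $n_i(y)$ be the number of points of $W\cap A_i$ over $y\in c$.

A circle in $W$ covers $c$, so it contributes a constant to $n_i$. An arc winds monotonically through a bounded interval of the universal cover of $c$, so its contribution has total variation at most $2$.

The curve $y(\theta)=Pz(\theta)/|Pz(\theta)|$ runs once around $c$ as $\theta$ runs through $[0,2\pi)$. For all but finitely many $\theta$,
$$U_i(\theta)=n_i(y(\theta))+n_i(-y(\theta)).$$
Thus the essential total variations $V_i$ of the periodic functions $U_i$ satisfy $\sum_iV_i\le4\big(2D+\#(\Gamma\cap\Lambda)\big)$. It follows that
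$$\sum_i\frac1{\delta_i}\int_0^{2\pi}|U_i(\theta+\delta_i)-U_i(\theta)|\,d\theta\le4\big(2D+\#(\Gamma\cap\Lambda)\big).$$

*Averaging.* The law of $(z(\theta),z(\theta+\delta))$ does not depend on $\theta$. Taking expectations gives
$$\sum_i\frac1{\delta_i}\,\mathbb E|U_i(\delta_i)-U_i(0)|\le\frac4\pi\big(\tau(\Gamma)+D\big).$$
Now pass from $G$ to $G^{\delta_i}$ by rotating one column at a time. Each intermediate matrix is standard Gaussian and independent of the unused columns of $G'$, and $u_i$ is symmetric in the columns. Each of the $k+1$ steps therefore has expected absolute increment $\mathbb E|U_i(\delta_i)-U_i(0)|$. The triangle inequality concludes the proof. ∎

### 3.3 The inequality

Put $\Phi(a):=a\,\ell(a)$ and $\Phi(0):=0$.

**Theorem 3.3.** *Every smooth partition of $X$ satisfies*
$$\sum_i\Phi(\sigma(A_i))\le(k+1)\big(2\tau(\Gamma)+4D\big).$$

*Proof.* Write $a_i=\sigma(A_i)$. Suppose first that $a_i\le1/15$, and take
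$$\delta_i=\frac2{\sqrt{\log(1/2a_i)}}\le\frac\pi2 .$$
For each integer $s\ge1$, the set $S_s=\{u_i\ge s\}$ has probability at most $\mathbb E u_i=2a_i$. Since $(2a_i)^{\delta_i^2/4}=e^{-1}$, inequality (2.3) gives
$$\mathbb P(G\in S_s,\ G^{\delta_i}\in S_s)\le e^{-1}\,\mathbb P(G\in S_s).$$
The function $u_i$ takes non-negative integer values, and $G^{\delta_i}$ has the same law as $G$. Hence
$$\mathbb E|u_i(G)-u_i(G^{\delta_i})|=2\sum_{s\ge1}\mathbb P(G\in S_s,\ G^{\delta_i}\notin S_s)\ge4(1-e^{-1})\,a_i\ge2a_i .$$
Lemma 3.2 now yields
$$\sum_{a_i\le1/15}a_i\sqrt{\log(1/2a_i)}\le\frac4\pi(k+1)\big(\tau(\Gamma)+D\big).$$

For these indices, $\ell(a_i)\le\sqrt{\log(1/2a_i)}+\sqrt{\log(15ed)}$. For the others, $\ell(a_i)\le\sqrt{\log(15ed)}$. Finally, $\sum_ia_i\le d$ and $d\sqrt{\log(15ed)}\le2d^2\le2D$. Adding these bounds proves the theorem. ∎

## 4 The decomposition

### 4.1 Cheap cuts

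Splitting a set increases the sum in Theorem 3.3. We first quantify the gain.

**Lemma 4.1.** *For $0<a\le d$ and $0<s<1$,*
$$\Phi(sa)+\Phi((1-s)a)-\Phi(a)\ge\frac{a\,I(s)}{5\,\ell(a)}.$$

*Proof.* By symmetry, assume $s\le1/2$, and put $y=\sqrt{\log(1/s)}\ge\sqrt{\log2}$. Since $\ell$ is decreasing, the left side is at least
$$sa\big(\ell(sa)-\ell(a)\big)=\frac{sa\,y^2}{\ell(sa)+\ell(a)}.$$
Using $\ell(a)\ge1$, we have
$$\ell(sa)+\ell(a)\le2\ell(a)+y\le\big(1+2/\sqrt{\log2}\big)\,\ell(a)\,y\le3.5\,\ell(a)\,y .$$
By (2.4), $sy\ge I(s)/\sqrt2$, and $3.5\sqrt2<5$. ∎

**Proposition 4.2.** *For every $0<\kappa<\sigma(X)$ there is a smooth partition with*
$$\sum_i\Phi(\sigma(A_i))\le8(k+1)D,\qquad\tau(\Gamma)\le2D,$$
*and with the following property. Let $A$ be one of its parts, let $f\in C^\infty(X)$, and let $t$ be a regular value of $f$. If both $A\cap\{f>t\}$ and $A\cap\{f<t\}$ have volume at least $\kappa$, then*
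$$\tau(A\cap\{f=t\})\ge\frac{\sigma(A)\,I(\mu_A(f>t))}{20(k+1)\,\ell(\sigma(A))}.\tag{4.1}$$

*Proof.* Start with the partition $\{X\}$. Suppose that some part $A$ and some regular level set of a smooth function give sets $A^+=A\cap\{f>t\}$ and $A^-=A\cap\{f<t\}$, both of volume at least $\kappa$, such that
$$\tau(A\cap\{f=t\})<\frac{\Phi(\sigma(A^+))+\Phi(\sigma(A^-))-\Phi(\sigma(A))}{4(k+1)}.$$
Then replace $A$ by $A^+$ and $A^-$. The result is again a smooth partition. All parts have volume at least $\kappa$, so the process stops after finitely many steps. At that point Lemma 4.1 gives (4.1).

Let $\Sigma=\sum_i\Phi(\sigma(A_i))$ for the final partition. Summed over all steps, the numerators above telescope, so
$$\tau(\Gamma)\le\frac{\Sigma}{4(k+1)}.$$
Theorem 3.3 then gives $\Sigma\le\Sigma/2+4(k+1)D$. Thus $\Sigma\le8(k+1)D$ and $\tau(\Gamma)\le2D$. ∎

### 4.2 Passing to the limit

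*Proof of Theorem 1.1.* Apply Proposition 4.2 along a sequence $\kappa\to0$. List the parts as $A_1^\kappa,A_2^\kappa,\dots$ in order of non-increasing volume, and complete the list with empty sets.

*Construction of the pieces.* Since $\sigma(A_j^\kappa)\le d/j$, the entropy bound gives
$$\sum_{j>J}\sigma(A_j^\kappa)\le\frac{8(k+1)D}{\sqrt{\log(eJ)}}\qquad(J\ge1).\tag{4.2}$$
The boundary of $A_j^\kappa$ in $X$ lies in the interface. Its perimeter in $X$ is therefore bounded uniformly in $\kappa$.

By the compactness theorem for sets of finite perimeter [AFP00, Chapter 3] and a diagonal argument, we may assume that $\mathbf 1_{A_j^\kappa}\to\mathbf 1_{\Omega_j}$ almost everywhere for every $j$. As $\sigma(X)<\infty$, the convergence also holds in $L^1(\sigma)$. The sets $\Omega_j$ are disjoint up to null sets, and by (4.2) their volumes add up to $\sigma(X)$. We discard those of volume zero. Fatou's lemma gives the entropy bound.

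*Isoperimetry.* Fix $j$, and let $f$ be smooth with $|\nabla f|\in L^1(\sigma)$. By Sard's theorem, almost every $t$ is a regular value. If $t$ is regular and $0<\mu_{\Omega_j}(f>t)<1$, then both sides of $\{f=t\}$ in $A_j^\kappa$ have volume at least $\kappa$ once $\kappa$ is small. So (4.1) applies for such $t$. For the other regular values, $I(\mu_{\Omega_j}(f>t))=0$.

Fatou's lemma and (2.2) now give
$$\frac{\omega_j}{20(k+1)\ell(\omega_j)}\int_{\mathbb R}I(\mu_{\Omega_j}(f>t))\,dt\le\liminf_{\kappa\to0}\frac4{\sqrt m}\int_{A_j^\kappa}|\nabla f|\,d\sigma=\frac4{\sqrt m}\int_{\Omega_j}|\nabla f|\,d\sigma .$$
This is $\mathsf{GI}(L_j)$ for $f$.

A bounded Lipschitz function is a limit of smooth functions in $W^{1,1}(X)$, by the Meyers–Serrin theorem. Along such a sequence, $\mu_{\Omega_j}(f>t)$ converges for all but countably many $t$. The inequality therefore extends by Fatou's lemma. Truncation removes the boundedness assumption. ∎

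*Proof of Corollary 1.2.* Let $E$ consist of the pieces with $\ell(\omega_j)>M$ and of the null set not covered by any piece. The entropy bound gives $\sigma(E)\le\varepsilon$.

Every other piece has volume at least $d\,e^{1-M^2}$, so there are at most $e^{M^2}$ of them. Each satisfies $\mathsf{GI}(L)$. The two inequalities follow from Lemma 2.1 and the bound $\gamma(|y|>s)\le e^{-s^2/2}$. ∎

## 5 Limits of real algebraic manifolds

We use the following closure property. Suppose that the measures $(T_n)_\#\gamma$ converge weakly, where $T_n$ is non-decreasing and $L_n$-Lipschitz, and $L_n\to L$. Then $T_n(0)$ is bounded. By Arzelà–Ascoli, the limit is $T_\#\gamma$ for a non-decreasing $L$-Lipschitz map $T$. In particular, on a fixed metric space, a weak limit of $L_n$-normal measures is $L$-normal.

*Proof of Theorem 1.3.* Let $\Omega_j^n$ be the pieces of $X_n$, in order of non-increasing volume. After passing to a subsequence,
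$$w_j^n:=\sigma(\Omega_j^n)/\sigma(X_n)\to w_j\qquad\text{for every }j.$$
The tail bound (4.2) also holds for these pieces, so $\sum_jw_j=1$. Fatou's lemma gives the stated bound on the weights. We keep only the indices with $w_j>0$, and put
$$K_j=80(k+1)\lambda\,\ell(vw_j).$$

*Decomposing a member of $\mathcal P$.* For $Y\in\mathcal P$, let $\mathcal K(Y)$ be the set of sequences $(\nu_j)$ of probability measures on $Y$ such that $\sum_jw_j\nu_j=\mu_Y$ and each $\nu_j$ is $K_j$-normal. We claim that $\mathcal K(Y)\neq\emptyset$.

Choose mm-spaces $Y_n$ dominated by $t_nX_n$ that converge to $Y$ in the box distance. Embed them in a common space so that $\mu_{Y_n}\to\mu_Y$ weakly. Let $\nu_j^n$ be the image of $\mu_{\Omega_j^n}$ in $Y_n$.

A $1$-Lipschitz function on $Y_n$ pulls back to a function on $X_n$ that is $t_n$-Lipschitz on a set of full measure. By McShane's extension on each component, it agrees almost everywhere with a $t_n$-Lipschitz function. Theorem 1.1 and Lemma 2.1 show that $\nu_j^n$ is normal, with a constant tending to $K_j$.

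Since $w_j^n\nu_j^n\le\mu_{Y_n}$, the measures $\nu_j^n$ are tight for each $j$. Along a subsequence they converge to measures $\nu_j$ with $\sum_jw_j\nu_j\le\mu_Y$. Both sides have mass one, so equality holds. Lipschitz functions on $Y$ extend to the common space, so each $\nu_j$ is $K_j$-normal on $Y$. This proves the claim.

*Passing to the inverse limit.* The set $\mathcal K(Y)$ is compact in the product of the weak topologies: it is closed, and $\nu_j\le\mu_Y/w_j$ gives tightness.

Take $Y_s$ and $\mathsf Y$ from Theorem 2.2. Push-forward maps $\mathcal K(Y_{s+1})$ continuously into $\mathcal K(Y_s)$. An inverse limit of non-empty compact Hausdorff spaces is non-empty, so there is a consistent choice of decompositions. Kolmogorov's theorem gives probability measures $\mu_j$ on $\mathsf Y$ with $\sum_jw_j\mu_j=\mu_{\mathsf Y}$ and with $K_j$-normal marginals.

Convergence in $\mu_{\mathsf Y}$-measure implies convergence in $\mu_j$-measure. The second part of Theorem 2.2 and the closure property above therefore show that $\mu_j$ is $K_j$-normal.

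If $\lambda=0$, the distance from a point in the support of a marginal of $\mu_j$ is almost surely constant, and hence zero. All marginals are then Dirac masses, and so is $\mu_j$. ∎

## 6 Applications

### 6.1 Zero sets and positivity sets

Let $p$ be a real polynomial of degree at most $r$ that does not vanish identically on $S^N$. Then
$$Q(x)=|x|^{2r}\,p(x/|x|)\,p(-x/|x|)$$
is a non-zero form of degree $2r$.

Up to a null set, $\{p>0\}$ is a union of components of $X(\mathbb{CP}^N,Q)$. It thus has type $(0,1,2r)$.

Next, let $Z$ be the reduced hypersurface $\{Q=0\}$. On each component of $X(Z,1)$, the analytic function $p$ vanishes either identically or on a null set. Up to an $\mathcal H^{N-1}$-null set, $\{p=0\}$ therefore has type $(1,2r,0)$. If $p$ is homogeneous, one can use $p$ in place of $Q$.

Removing these null sets can only increase length distances. Our conclusions consequently apply to Lipschitz functions on the original sets.

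### 6.2 Low-energy modes

*Proof of Corollary 1.4.* Let $\Omega_1,\dots,\Omega_J$ be the pieces of $X\setminus E$, and put $e_j=\omega_j^{-1/2}\mathbf 1_{\Omega_j}$. The Poincaré inequality of Lemma 2.1, applied on each piece, gives
$$\int_{X\setminus E}f_i^2\,d\sigma\le\sum_{j\le J}\langle f_i,e_j\rangle^2+L^2\int_X|\nabla f_i|^2\,d\sigma .$$
Sum over $i$. By Bessel's inequality, $\sum_i\langle f_i,e_j\rangle^2\le1$ for each $j$. ∎

### 6.3 Examples

*Proof of Proposition 1.5.* The indicator of a connected component has zero gradient. Hence a piece satisfying any of our inequalities lies, up to a null set, in a single component.

*(1) A connected quadric.* For $N\ge3$ and small $\eta>0$, let
$$X=\{x\in S^N:\ x_0^2=\eta(\tfrac12-x_1)\}.$$
This is a smooth connected hypersurface, obtained by rotating an arc of a parabola. Its two sheets $\{x_0>0\}$ and $\{x_0<0\}$ meet only where $x_1=\frac12$. Therefore
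$$f=\operatorname{sgn}(x_0)\,(\tfrac12-x_1)$$
is $1$-Lipschitz for the length distance.

As $\eta\to0$, the volume measure of each sheet converges weakly to that of the cap $\{x_0=0,\ x_1\le\frac12\}$. Choose $\eta=\eta_N$ small enough. Since $x_1$ concentrates at $0$ on a great sphere, $\sigma(X)\to2$, and the law of $f$ tends to $\frac12(\delta_{-1/2}+\delta_{1/2})$.

*(2) Many pieces.* For $r\le N$ and small $\eta>0$, the set $\{x_1^2\cdots x_r^2>\eta\}\subset S^N$ has type $(0,1,2r)$ and volume close to $1$. The signs of $x_1,\dots,x_r$ divide it into $2^r$ congruent parts that are open and closed. At least $2^{r-1}$ pieces are needed to cover half of it.

*(3) Small volume.* For $0<\eta<(N+1)^{-2}$, consider
$$\Big\{x\in S^N:\ \sum_{i=0}^N\big(x_i^2-\tfrac1{N+1}\big)^2=\eta\Big\}.$$
The left side takes values on both sides of $\eta$, so this set has dimension $N-1$. It avoids all coordinate hyperplanes and is invariant under changes of sign. It therefore splits into $2^{N+1}$ congruent parts that are open and closed.

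*(4) The scale.* Let $\Omega\subset S^m$ have volume $\omega$, and let $\bar x$ be its barycentre. Every unit linear form has second moment $1/(m+1)$ on $S^m$, so $|\bar x|^2\le1/(\omega(m+1))$. Suppose that $\mu_\Omega$ satisfies $\mathsf{GI}(L)$. Summing the Poincaré inequality over the coordinate functions gives
$$1-\frac1{\omega(m+1)}\le1-|\bar x|^2\le mL^2 .$$
For fixed $\omega$, this forces $L\ge(1-o(1))/\sqrt m$. ∎
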